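# Simple modules of polynomial growth and two-sided ideals for Lie algebras of vector fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathcal V$ be the Lie algebra of vector fields on a smooth irreducible affine variety $X$. We classify all simple $\mathcal V$-modules of finite Gelfand–Kirillov dimension in terms of simple modules over Noetherian algebras of jets on the powers of $X$. No action of functions and no weight decomposition is assumed. We deduce the Bernstein inequality for $\mathcal V$, the classification of simple holonomic $\mathcal V$-modules, and the Billig–Bouaziz differentiability conjecture. We also classify the nonzero primitive ideals of $U(\mathcal V)$ and prove that $U(\mathcal V)$ has the ascending chain condition on two-sided ideals. The last statement was an open conjecture even for the Witt algebra.

## 1. Introduction

Throughout, $\Bbbk$ is algebraically closed of characteristic $0$, and $X$ is a smooth irreducible affine variety of dimension $n\ge1$. Put $A=\Bbbk[X]$, $\mathcal V=\operatorname{Der}A$ and $U=U(\mathcal V)$. We write $\mathcal D$ for differential operators and $\Omega^p$ for $p$-forms. An $A\mathcal V$-module is a module over $A\#U$.

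### Previous results

Billig and Rocha [BR1] proved the Bernstein inequality for $A\mathcal V$-modules on $\mathbb A^n$. Over an uncountable field, they showed that the holonomic ones (finitely generated, of GK dimension $n$) are differentiable. They also showed that the simple holonomic ones are tensor products of a $\mathcal D$-module and a finite-dimensional $\mathfrak{gl}_n$-module. In [BR2] they treated general $X$, assuming differentiability. Billig and Bouaziz [BB] conjectured that this assumption is automatic.

These results presuppose an action of $A$. Without it, the main classification theorems concern affine spaces and tori, and impose conditions on a Cartan subalgebra [Ma, BF, XL, GS, GLLZ].

For the Witt algebras ($X=\mathbb A^1$ or $\mathbb G_m$), the ring $U$ is not Noetherian [SW]. The ascending chain condition (ACC) on its two-sided ideals is a conjecture going back to [SW, PS], recorded as open in [Ph, Pe]. The best partial results are the following.

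- Proper quotients of $U$ have finite GK dimension [IS].
- Radical Poisson ideals of $\operatorname{Sym}\mathcal V$ satisfy ACC [LS].
- The images of $U$ under the "orbit homomorphisms" satisfy ACC, and for $\mathbb A^1$ their primitive ideals are known [Ph].
- For $\mathbb G_m$, every nonzero ideal contains a discriminant ideal [Pe].

### New results

Let $A_k=A^{\otimes k}$, with the diagonal action of $\mathcal V$. We name tensor factors by variables running over $X$, and write $I(x,z)$ for the ideal of the locus $x=z$. Put
$$\mathfrak d_k=\prod_{i<j\le k}I(x_i,x_j),\qquad \mathfrak a(z)=\prod_{i\le k}I(x_i,z),\qquad K_{k,N}=\mathfrak a(z)^N(A_k\otimes\mathcal V).$$
Here $z$ is the variable of $\mathcal V$, and empty products are unit ideals. Define
$$C_{k,N}=(A_k\#U)/(K_{k,N}),\qquad B_N=C_{1,N},\qquad K_N=K_{1,N}.$$
These algebras are Noetherian (§3), and $B_1=\mathcal D$. An $A\mathcal V$-module is *differentiable* if it is a $B_N$-module for some $N$.

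A *$k$-point module* is a module $S$ over $C_{k,N}\rtimes\mathfrak S_k$ for some $N$. Call it *admissible* if:

- $S$ is simple and $\mathfrak d_kS\neq0$;
- when $k\ge1$, no nonzero vector is killed by $I(x_1,z)\prod_{i>1}I(x_i,z)^N(A_k\otimes\mathcal V)$.

The second condition says that $S$ is not a $\mathcal D$-module in any variable, and does not depend on $N$ (§7.1). For $k=0$ the only admissible module is the trivial one.

**Theorem A.**

1. A simple $\mathcal V$-module has finite GK dimension if and only if its annihilator in $U$ is nonzero.
2. If $S$ is an admissible $k$-point module, then $S^{\mathfrak S_k}$ has a smallest nonzero $\mathcal V$-submodule $M(S)$. The map $(k,S)\mapsto M(S)$ is a bijection, on isomorphism classes, onto the simple $\mathcal V$-modules of finite GK dimension.
3. $\operatorname{GKdim}M(S)=\operatorname{GKdim}S$. This number is an integer and is at least $kn$.

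**Corollary B.**

1. Every $\mathcal V$-module with nonzero action has GK dimension at least $n$.
2. A nontrivial simple $\mathcal V$-module of GK dimension $g<2n$ is $M(S)$ for a unique simple $A\mathcal V$-module $S$ of GK dimension $g$ that is not a $\mathcal D$-module. If $S=\Omega^p\otimes_AP$ with $P$ a $\mathcal D$-module, then $M(S)=\mathrm d(\Omega^{p-1}\otimes_AP)$. Otherwise $M(S)=S$.
3. Every finitely generated $A\mathcal V$-module of GK dimension less than $2n$ is differentiable. In particular, the Billig–Bouaziz conjecture holds.

Thus the modules of [BR1, BR2] and their de Rham submodules account for all simple $\mathcal V$-modules of GK dimension $n$. The simplicity of tensor modules was known in many cases [LLZ, BR2]. The new point in part 2 is exhaustion.

Let $\mathfrak g_N$ be the Lie algebra of formal vector fields in $n$ variables vanishing at the origin, modulo those vanishing to order $N$. Let $\mathcal P=\bigcup_N\operatorname{Prim}U(\mathfrak g_N)$, with the augmentation ideal removed.

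**Theorem C.** The nonzero primitive ideals of $U$ are in natural bijection with the finite multisets of elements of $\mathcal P$.

**Theorem D.** The algebra $\operatorname{Sym}\mathcal V$ satisfies ACC on Poisson ideals. Hence $U$ satisfies ACC on two-sided ideals.

Theorem D covers both Witt algebras. It does not cover the positive Witt algebra of [PS], which is not of the form $\operatorname{Der}A$.

The central step is to turn a growth bound into an exact identity. A dimension count gives relations in a bounded range of degrees (§4), and a division argument propagates them to all degrees (§2).

Several ideas have antecedents. The ideals $J_{k,N}$ below generalize the differentiators of [BF] and the discriminant ideals of [Pe]. Lemma 5 extends a one-variable construction of [FKK], and Proposition 7 extends [Pe, Proposition 1.2]. The count in §4 is modelled on Joseph's proof of the Bernstein inequality. Proposition 10 is a many-point relative of the $A$-cover of [BF].

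## 2. Propagating relations

Let $T_k=\mathcal V^{\otimes k}$, an $A_k$-module with the diagonal action of $\mathcal V$. Multiplication $\mu:T_k\to U$ is equivariant for the adjoint action. Hence
$$J_{k,N}=U\mu(\mathfrak d_k^NT_k)$$
is a two-sided ideal. It is nonzero by PBW, and it decreases as $k$ and $N$ grow. We have $J_{0,N}=U$ and $J_{1,N}=U\mathcal V$.

**Lemma 1.** A nonzero $\mathcal V$-stable ideal of $A_k$ contains a power of $\mathfrak d_k$.

*Proof.* At a tuple of distinct points, the diagonal vector fields span the tangent space of $X^k$. The localized ideal is therefore stable under all derivations, so it is the unit ideal. Apply the Nullstellensatz. ∎

The bracket $\operatorname{br}:T_2\to\mathcal V$ sends $(f(z)-f(y))\,\xi\otimes\eta$ to $\xi(f)\eta+\eta(f)\xi$. This expression is $A$-bilinear in $\xi,\eta$, and such fields span every tangent space. So, with $I=I(y,z)$, the map $\operatorname{br}:IT_2\to\mathcal V$ is $A_2$-linear and onto, where $A_2$ acts on $\mathcal V$ through the diagonal. This has two consequences.

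**(2.1)** If $H\in I(y,z)^2T_m$ for adjacent factors $y,z$, then swapping these factors does not change $\mu(H)$.

**(2.2)** Each $\xi\in\mathcal V$ has a lift $\hat\xi\in IT_2$ with $\operatorname{br}(\varphi\hat\xi)=\varphi(x,x)\xi$ for all $\varphi\in A_2$.

Fix generators $t_1,\dots,t_\nu$ of $A$ and a finite-dimensional space $\Xi$ with $A\Xi=\mathcal V$. Let $A_k^{\le d}$ consist of the polynomials of total degree at most $d$ in the $t_a(x_i)$. Put $T_k^{\le d}=A_k^{\le d}\Xi^{\otimes k}$ and $\mathcal V^{\le d}=T_1^{\le d}$. Let $U^{\le d}$ be spanned by the products $\xi_1\cdots\xi_m$ with $\xi_i\in\mathcal V^{\le d_i}$ and $\sum(d_i+1)\le d$. The letter $c$ denotes constants, which may change from line to line.

By (2.2), $\mathcal V^{\le d+e}\subset[\mathcal V^{\le d+c},\mathcal V^{\le e+c}]$. Hence $\mathcal V^{\le d+1}\subset[\mathcal V^{\le d},\mathcal V^{\le2c+1}]$ for $d\ge c$. So $\mathcal V$ is perfect and finitely generated (compare [AR, Bo]), and $U^{\le d}\subset(\Bbbk+\mathcal V^{\le2c+1})^d$. Thus the spaces $U^{\le d}$ compute GK dimensions.

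Let $\Delta_k$ be the span of the products $\prod_{i<j}(t_{a_{ij}}(x_i)-t_{a_{ij}}(x_j))$. This finite-dimensional space generates $\mathfrak d_k$. Put
$$\Theta_k(N,d)=\mu(\Delta_k^NT_k^{\le d}).$$

**Lemma 2.** For $k\ge1$ there is $c$ such that, for all $N,L\ge2$ and $d,e\ge0$:

(a) $[\mathcal V^{\le e},\Theta_k(N,d)]\subset\Theta_k(N,d+e+c)$.

(b) $\Theta_k(4N,2d)\subset\Theta_k(N,d+cN)^2$. In particular $J_{k,4N}\subset J_{k,N}^2$.

(c) $\Theta_k(L,e)\,\Theta_{k+1}(N,d)\subset U\Theta_{k+1}(N,cL)+U\Theta_{k+1}(L,d+e+cN)$.

*Proof.* (a) For $\xi\in\mathcal V^{\le e}$ we have $\xi(t_a)\in A^{\le e+c}$ and $[\xi,\Xi]\subset\mathcal V^{\le e+c}$. For $g\in A^{\le e+c}$, the difference $g(x_i)-g(x_j)$ is a combination of the $t_a(x_i)-t_a(x_j)$ with coefficients in $A_k^{\le e+c}$. Apply the Leibniz rule.

(b) Consider $G=b\prod_i m_i(x_i)\,\xi_1\otimes\dots\otimes\xi_k$. Here $\xi_i\in\Xi$, the $m_i$ are monomials with $\sum\deg m_i\le2d$, and $b$ has $4N$ difference factors for each pair $i<j$.

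Replace each variable $x_i$ by two variables $y_i,z_i$. Write $m_i=m_i'm_i''$, with degrees differing by at most one. For each $i<j$, distribute the $4N$ factors equally among $(y_i,y_j)$, $(y_i,z_j)$, $(z_i,y_j)$ and $(z_i,z_j)$. Call the resulting product $\tilde b$, and set
$$H=\tilde b\prod_i m_i'(y_i)m_i''(z_i)\;\hat\xi_1\otimes\dots\otimes\hat\xi_k .$$
By (2.2), $\operatorname{br}^{\otimes k}H=G$. So $\mu(G)$ is a signed sum of terms $\mu(H')$, where $H'$ comes from $H$ by swapping some of the pairs $y_i,z_i$. By (2.1) we may reorder the factors of $H'$ as $y_1,\dots,y_k,z_1,\dots,z_k$. The result lies in $\Delta_k^NT_k^{\le d+cN}\otimes\Delta_k^NT_k^{\le d+cN}$.

(c) Use variables $y_1,\dots,y_k,z_0,\dots,z_k$. The left side is spanned by elements $\mu(b(y)f(z)m\,\xi)$ with $b\in\Delta_k^L$, $f\in\Delta_{k+1}^N$, $\xi\in\Xi^{\otimes(2k+1)}$, and $m$ a polynomial of degree at most $d+e$.

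The polynomial $q_{aj}=\prod_i(t_a(z_j)-t_a(y_i))$ is homogeneous and monic in $t_a(z_j)$. Division in the polynomial ring gives
$$m=m_0+\sum_{a,j} q_{aj}^Lm_{aj}.$$
Here $\deg m_{aj}\le d+e$, and $m_0$ has degree less than $kL$ in each $t_a(z_j)$. The term with $m_0$ lies in $U\Theta_{k+1}(N,cL)$.

In the term with $q_{aj}^L$, the factor $f$ and (2.1) let us move $z_j$ in front of the other $z$'s. Since $bq_{aj}^L\in\Delta_{k+1}(y,z_j)^L$, this term lies in a sum of spaces
$$\Theta_{k+1}(L,d_0)\mathcal V^{\le d_1}\cdots\mathcal V^{\le d_k},\qquad \textstyle\sum d_i\le d+e+cN.$$
Move the last $k$ factors to the left using (a). ∎

**Proposition 3.** There are constants $\gamma_k$ with the following property. Let $v\ne0$ be a vector in any $\mathcal V$-module, and suppose $\Theta_k(N,\gamma_kN)v=0$ for some $N\ge2$. Then $Uv$ contains a nonzero vector killed by some $J_{j,L}$.

*Proof.* For $k=1$ this follows from finite generation of $\mathcal V$. Suppose $\gamma_k$ is given. Lemma 2(c), followed by (b), gives a constant $c'$ with
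$$\Theta_k(4N,4\gamma_kN)\,\Theta_{k+1}(N,d+1)\subset U\Theta_{k+1}(N,d/2+c'N).$$
Take an integer $\gamma_{k+1}\ge2c'$, and suppose $\Theta_{k+1}(N,\gamma_{k+1}N)v=0$. If $J_{k+1,N}v=0$, we are done.

Otherwise let $d\ge\gamma_{k+1}N$ be the largest integer with $\Theta_{k+1}(N,d)v=0$. Choose $0\ne w\in\Theta_{k+1}(N,d+1)v$. The displayed inclusion gives $\Theta_k(4N,4\gamma_kN)w=0$. Apply the induction hypothesis to $w$. ∎

## 3. Jet algebras

Write $C=C_{k,N}$ and $B=B_N$. The space $A_k\otimes\mathcal V$ is a Lie–Rinehart algebra with enveloping algebra $A_k\#U$. Its ideal $K_{k,N}$ commutes with $A_k$. The quotient $\mathcal A_{k,N}$ is a finitely generated $A_k$-module, and $C$ is its enveloping algebra.

Give the $t_a(x_i)$ degree $1$, and give finitely many generators of $\mathcal A_{k,N}$ a large degree. This filters $C$ by finite-dimensional spaces, with finitely generated commutative associated graded ring. Hence $C$ is Noetherian, and its nonzero finitely generated modules have integer GK dimension [MR, Chapter 8].

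There is a homomorphism $C\to B^{\otimes k}$ with $\xi\mapsto\sum_i\xi^{(i)}$. Away from the zeros of $\mathfrak d_k$, the ideals $I(x_i,z)$ are pairwise comaximal. The Chinese remainder theorem, applied to $\mathcal A_{k,N}$, gives
$$C[h^{-1}]\cong B^{\otimes k}[h^{-1}]\qquad(0\ne h\in\mathfrak d_k).\tag{3.1}$$
These are Ore localizations, since $\operatorname{ad}h$ is locally nilpotent. In particular, each element of $B^{\otimes k}$ is multiplied into the image of $C$ by a power of $\mathfrak d_k$.

**Lemma 4.** The map $A_k\otimes T_m\to C$, $a\otimes H\mapsto a\cdot\mu(H)$, kills $\mathfrak a(z_j)^{N+m}(A_k\otimes T_m)$ for each $j$. For every sufficiently large $L$, the following hold in $C$:

(a) $J_{k+1,L}=0$.

(b) $J_{k,L}\subset\mathfrak d_kC=C\mathfrak d_k$.

(c) There are $c$ and a finite-dimensional $E\subset A_k$ with $A_k^{\le d}\cdot\Theta_k(L,d)\subset E\cdot U^{\le2d+c}$ for all $d$.

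*Proof.* For $j=1$ the exponent $N$ suffices by definition. For $j>1$, move the first vector field to the left using $a\cdot\xi=\xi\cdot a-\xi(a)$. This lowers the exponent of $\mathfrak a(z_j)$ by at most one, so induction applies.

On the zero set of $\mathfrak b=\sum_j\mathfrak a(z_j)^{N+m}$, each $z_j$ is one of the $x_i$. If $m=k+1$, two of the $z_j$ coincide there, and the Nullstellensatz gives (a).

If $m=k$ and the $z_j$ are distinct, then $x$ is a permutation of $z$. So for large $L$,
$$\mathfrak d_k(z)^L\subset\mathfrak d_k(x)+\mathfrak b,\qquad \mathfrak d_k(z)^L\prod_j(t_a(x_i)-t_a(z_j))^L\subset\mathfrak b.$$
The first inclusion gives (b). The second gives (c) by division, as in Lemma 2(c). ∎

Let $A$ act on $\mathcal V\otimes U$ through the first factor, and write $\mu$ also for multiplication $\mathcal V\otimes U\to U$.

**Lemma 5 (separation).** Let $G=G_1\otimes\dots\otimes G_k$ with $G_i\in\mathcal V\otimes U$. For large $L$ and every $a\in\mathfrak d_k^L$, there is $u_a\in U$ whose image in $B^{\otimes k}$ is
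$$\sum_{\sigma\in\mathfrak S_k}\sigma\,\mu^{\otimes k}(aG)\,\sigma^{-1},$$
and whose image in $B^{\otimes j}$ is zero for $j<k$. For fixed $h\in\mathfrak d_k^L$ and all $a\in hA_k^{\le d}$, one can take $u_a\in U^{\le d+c}$.

*Proof.* By linearity assume $G_i\in T_{m_i}$. Then $G\in T_m$, and its variables form $k$ nonempty blocks. The function $a$ depends on the first variable of each block.

For $H\in T_m$, the image of $\mu(H)$ in $B^{\otimes j}$ is a sum over all assignments of the $m$ variables to the $j$ tensor factors. Put $s=2(N+m)$. A term that assigns $y$ and $z$ to the same factor vanishes if $H\in I(y,z)^sT_m$. This follows from Lemma 4 for $B$, since $I(y,z)\subset I(x,y)+I(x,z)$.

Let $\mathfrak b'$ be the product of the $I(y,z)^s$ over pairs in different blocks. Let $\mathfrak b''$ be their sum over pairs in the same block. By the Nullstellensatz, $\mathfrak d_k^L\subset\mathfrak b'+\mathfrak b''$ for large $L$. Write $a=a'+a''$ accordingly, and put $u_a=\mu(a'G)$.

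Only assignments that keep different blocks apart contribute. There are none for $j<k$. For $j=k$ they are the bijections from blocks to factors. Finally, $\mu^{\otimes k}(a''G)=0$ in $B^{\otimes k}$. For the degree bound, decompose $h$ once. ∎

For $f\in A$ and $\xi\in\mathcal V$, put $\kappa_r(f,\xi)=(f(z)-f(x))^r(1\otimes\xi)\in K_r$. Let $r\ge1$. In $B_{r+1}$ these elements commute with $A$, are $A$-linear in $\xi$, and span the image of $K_r$ by polarization. In $B_{r+1}$ we also have
$$\mu\big((f(z)-f(y))^{2r}\xi\otimes\eta\big)=(-1)^r\binom{2r}{r}\big(\kappa_r(f,\xi)-\delta_{r1}\xi(f)\big)\kappa_r(f,\eta).\tag{3.2}$$
Indeed, the map $\xi\otimes a\otimes\eta\mapsto\xi\cdot a\cdot\eta$, in variables $y,x,z$, kills multiples of $I(x,y)^{r+1}$ and of $I(x,z)^{r+1}$. Expand $f(z)-f(y)=(f(z)-f(x))-(f(y)-f(x))$. Only the middle binomial term survives.

The tensors in (3.2) span $I^{2r}T_2$. Hence, in $B_{r+1}$,
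$$\mu(\varphi G)=\mu(G)\cdot\varphi(x,x)\qquad(G\in I^{2r}T_2,\ \varphi\in A_2).\tag{3.3}$$

## 4. Polynomial growth forces an identity

**Lemma 6.** There is a nonzero symmetric $h\in\mathfrak d_k^2$ with the following property. For each $\theta\in\operatorname{End}_{A_k}T_k$, some $u\in U$ acts on $T_k$ as $h\sum_\sigma\sigma\theta\sigma^{-1}$, and as zero on $T_j$ for $j<k$. If $\theta$ is multiplication by an element of $A_k^{\le d}$, one can take $u\in U^{\le d+c}$.

*Proof.* The adjoint module $\mathcal V$ is a $B_2$-module, with $\kappa_1(f,\eta)\zeta=-\zeta(f)\eta$. For $r=1$, the element (3.2) acts as
$$\zeta\mapsto-2\zeta(f)\big(\xi(f)\eta+\eta(f)\xi\big).$$
These maps span $\operatorname{End}_A\mathcal V$, as one checks in each fibre. The $A_k$-module $\operatorname{End}_{A_k}T_k$ is generated by finitely many tensor products of endomorphisms of $\mathcal V$. Apply Lemma 5 and (3.3). ∎

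**Proposition 7.** Every nonzero ideal $\mathfrak i$ of $U$ contains some $J_{k,N}$.

*Proof.* We may assume $\mathfrak i\ne U$. Write a nonzero element of $\mathfrak i$ as $\mu(H)+u'$, with $0\ne H\in T_k$ symmetric and $u'\in\sum_{j<k}\mu(T_j)$. Choose an $A_k$-linear form $\lambda$ with $\lambda(H)\ne0$.

For $G\in T_k$, apply $\operatorname{ad}u$ to this element, where $u$ is given by Lemma 6 for $\theta=\lambda(\cdot)G$. By (2.1), the result is $k!\,\mu(h\lambda(H)G)$. So $\{a:\mu(aT_k)\subset\mathfrak i\}$ is a nonzero $\mathcal V$-stable ideal of $A_k$. Apply Lemma 1. ∎

**Proposition 8.** A nonzero $\mathcal V$-module of finite GK dimension contains a nonzero vector killed by some $J_{k,N}$.

*Proof.* Take $v\ne0$ and $g>0$ with $\dim U^{\le d}v\le d^g$ for large $d$. Fix $k>4g$, and set
$$Q_d=\{a\in A_k:\ \mu(aT_k^{\le d})\,U^{\le d}v=0\}.$$
These subspaces decrease with $d$. Multiplication by $A_k^{\le e}$ maps $Q_d$ into $Q_{d-e}$. A fixed $\xi\in\mathcal V$ maps $Q_d$ into $Q_{d-c}$, because
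$$\mu(\xi(a)G)=[\xi,\mu(aG)]-\mu(a\,\xi G).$$
Let $\mathfrak q$ be the set of $a\in A_k$ such that, for every $\gamma$, we have $a^N\in Q_{\gamma N}$ for all large $N$. By the binomial theorem, $\mathfrak q$ is an ideal.

*The ideal $\mathfrak q$ is $\mathcal V$-stable.* We use Ritt's trick. Put $a'=\xi(a)$ and $p_j=a^{N-j}a'^{\,2j}$. Then
$$a'\xi(p_j)-2j\,\xi(a')p_j=(N-j)p_{j+1}.$$
So $a^N\in Q_d$ implies $a'^{\,2N}\in Q_{d-cN}$, with $c$ depending only on $a$ and $\xi$.

*The ideal $\mathfrak q$ is nonzero.* A polynomial ring is a finite graded module over the invariants of a finite permutation group. So there are finitely many $G_j\in T_k$ with $T_k^{\le d}\subset\sum_j(A_k^{\le d})^{\mathfrak S_k}G_j$ for all $d$. Apply Lemma 6 to multiplication by symmetric functions, and note that $\operatorname{ad}(U^{\le d})u\subset UuU^{\le d}$. We obtain, for $f\in A_k$,
$$\mu(fG_j)\,U^{\le2d+c}v=0\text{ for all }j\quad\Longrightarrow\quad hf\in Q_d.$$

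Let $t$ be a nonconstant generator of $A$, and take $d=e^2$. Let $f$ range over the polynomials of degree at most $e$ in $t(x_1),\dots,t(x_k)$. They form a space of dimension $\binom{e+k}{k}$. The hypothesis above asks for the vanishing of finitely many linear maps between spaces of dimension $O(d^g)$. This imposes $O(e^{4g})$ linear conditions on $f$. So for every large $e$ there is such an $f\ne0$ with $hf\in Q_{e^2}$.

Choose $\xi$ with $\xi(t)\ne0$. Cramer's rule, applied to the diagonal fields $t^m\xi$ for $0\le m<k$, gives $D_i\in A_k\otimes\mathcal V$ with $D_i(t(x_j))=\delta_{ij}h_1$. We may take $h_1$ to be a nonzero multiple of $h$. These choices do not depend on $e$. We have
$$h_1D_i(h_1^mf)-mD_i(h_1)h_1^mf=h_1^{m+2}\partial_if .$$
At most $e$ differentiations turn $f$ into a nonzero constant. Hence $h_1^{2e+1}\in Q_{e^2-ce}$ for all large $e$, and $h_1\in\mathfrak q$.

*Conclusion.* By Lemma 1, $\mathfrak d_k^m\subset\mathfrak q$ for some $m\ge1$. If $b_1,\dots,b_s$ is a basis of $\Delta_k$, then $\Delta_k^{smN}\subset\sum_ib_i^{mN}A_k^{\le cN}$. Therefore $\Theta_k(smN,\gamma_ksmN)v=0$ for large $N$. Apply Proposition 3. ∎

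## 5. Passing to jet algebras

Call a vector in a $C$-module *diagonal* if it is killed by a power of $\mathfrak d_k$.

**Lemma 9.** Let $v,w$ be vectors in a $C$-module.

(a) If $w$ is not diagonal, then $\operatorname{GKdim}_CCw\ge kn$.

(b) If $w\in J_{k,L}v$, with $L$ as in Lemma 4, then $\operatorname{GKdim}_CCw\le\operatorname{GKdim}_UUv$.

*Proof.* (a) Replacing $w$ by an $A_k$-multiple, assume that its annihilator in $A_k$ is a prime $\mathfrak p\not\supset\mathfrak d_k$, of height $s$. Choose $f_1,\dots,f_s\in\mathfrak p$ and $D_1,\dots,D_s\in A_k\otimes\mathcal V$ with $D_i(f_j)\equiv\delta_{ij}g$ modulo $\mathfrak p$, where $g\notin\mathfrak p$. By induction on $|\alpha|$,
$$\mathfrak p^{|\alpha|+1}D^\alpha w=0,\qquad f^\beta D^\alpha w=\delta_{\alpha\beta}\,\alpha!\,(-g)^{|\alpha|}w\quad(|\beta|=|\alpha|).$$
So $\sum a_\alpha D^\alpha w\ne0$ whenever the $a_\alpha$ lie in a fixed linear complement of $\mathfrak p$ and are not all zero. This gives growth of order at least $d^{kn-s}d^s$.

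(b) Lemma 2(a) gives $U^{\le d}w\subset\Theta_k(L,cd)U^{\le cd}v$. By Lemma 4(c), $A_k^{\le d}U^{\le d}w\subset EU^{\le cd}v$. The $d$-th power of any fixed finite-dimensional subspace of $C$ lies in $A_k^{\le cd}U^{\le cd}$, so the claim follows. ∎

**Proposition 10.** Let $M=Uv$ be killed by $J_{k+1,N}$, but by no $J_{k,L}$. Then $\check M=C_{k,N}\otimes_UM$ is nonzero, and $\operatorname{GKdim}M\ge kn$.

*Proof.* We have $\check M=(A_k\otimes M)/K_{k,N}(1\otimes M)$. For $H\in\mathfrak d_k^NT_k$, the map $a\otimes m\mapsto\mu(aH)m$ descends to $\check M$, because $\mathfrak d_k\,\mathfrak a(z)=\mathfrak d_{k+1}$. Consequently
$$\mathfrak d_k^s(1\otimes m)=0\quad\Longrightarrow\quad J_{k,N+s}m=0.$$

The diagonal vectors form a submodule of the Noetherian module $\check M$, so a single $\mathfrak d_k^s$ kills them all. Take $L$ as in Lemma 4. If all of $1\otimes J_{k,L}M$ were diagonal, then $J_{k,N+s}J_{k,L}M=0$. By Lemma 2(b), this contradicts the hypothesis. So $J_{k,L}(1\otimes v)$ contains a non-diagonal vector. Apply Lemma 9. ∎

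## 6. Types

Consider the totally ordered set of symbols
$$\Omega^n<\dots<\Omega^1<[1]<[2]<\cdots.$$

**Lemma 11.** One can assign one of these *types* to each prime ideal $\mathfrak p\not\supset K_1$ of $B$, and a subspace $\mathcal G_\tau\subset\mathcal V\otimes U$ to each type $\tau$, with the following properties. Let $G\in\mathcal G_\tau$ and $a\in A$.

(a) Modulo a prime of type $\tau$, we have $\mu(aG)=\mu(G)\cdot a$ and $\mu(\mathcal G_\tau)\ne0$.

(b) Modulo a prime of lower type, $\mu(aG)=0$.

*Proof.* Let $r\ge1$ be maximal with $K_r\not\subset\mathfrak p$. If $\mu(I^{2r}T_2)\not\subset\mathfrak p$, assign the type $[r]$. Put $\mathcal G_{[r]}=I^{2r}T_2$. In the remaining cases, (3.2) vanishes in $B/\mathfrak p$.

Suppose this happens with $r\ge2$. Then the $\kappa_r(f,\xi)$ have square zero. They commute with $A$ and with each other, since $[K_r,K_r]\subset K_{2r-1}\subset K_{r+1}$. The image of $K_r$ is a finitely generated $A$-module, and $BK_r=K_rB$. So it generates a nonzero nilpotent ideal in a prime ring, which is impossible.

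Thus $r=1$. In local coordinates $s_i$, the Lie algebra $K_1/K_2=\Omega^1\otimes_A\mathcal V$ is $\mathcal O\otimes\mathfrak{gl}_n$, with $E_{ij}=\kappa_1(s_i,\partial/\partial s_j)$. The vanishing of (3.2) gives $E_{ii}^2=E_{ii}$, and $E_{ij}^2=0$ for $i\ne j$. A $\mathfrak{gl}_n$-module with these relations is integrable with weights in $\{0,1\}^n$. It is therefore a direct sum of exterior powers of the standard module.

The identity section $\varepsilon\in K_1/K_2$ is central in $B/\mathfrak p$ and satisfies $\prod_{p=0}^n(\varepsilon-p)=0$. By primeness $\varepsilon=p$ for one $p$, and $p\ne0$. Assign the type $\Omega^p$. For any $B/\mathfrak p$-module $Y$, the $A\mathcal V$-module $P=\operatorname{Hom}_{A,K_1}(\Omega^p,Y)$ is killed by $K_1$, so it is a $\mathcal D$-module. Evaluation $\Omega^p\otimes_AP\to Y$ is an isomorphism, as one checks locally.

Choose $\sum_ja_j\cdot u_j\in A\#U$, a polynomial in a lift of $\varepsilon$, that acts on every de Rham complex $\Omega^\bullet\otimes_AP$ as the projection $e_p$ onto degree $p$. Let $\mathcal G_{\Omega^p}$ consist of the elements $G_\xi=\sum_ja_j\xi\otimes u_j$, for $\xi\in\mathcal V$. Since $\mathrm d$ commutes with $U$, Cartan's formula gives
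$$\mu(aG_\xi)=\mathrm d\,\iota_{a\xi}e_p+\iota_{a\xi}e_p\,\mathrm d .$$
This is $\mathrm d\,\iota_\xi\circ a$ in degree $p$, and zero in degrees greater than $p$. The images of the $\iota_\xi$ span $\Omega^{p-1}\otimes P$. If $P\ne0$, then $\mathrm d$ is nonzero there, because $[\mathrm d,f]=\mathrm df\wedge{}$.

This proves (a) and (b) for $\tau=\Omega^p$. For $\tau=[r]$ they follow from (3.3) and the definitions. ∎

## 7. Proofs of Theorems A and C

The case $k=0$ gives the trivial module. Below, $k\ge1$, $N\ge2$, $\mathfrak d=\mathfrak d_k$ and $\pi=\sum_{\sigma\in\mathfrak S_k}\sigma$.

### 7.1. Localization

Let $S_0$ be a simple $C$-module with $\mathfrak dS_0\ne0$. Then $\mathfrak dS_0=S_0$, and $S_0$ has no nonzero diagonal vector. For $h\in A_k$, the $h$-power torsion is a submodule. So $h$ acts injectively unless it lies in the ideal of functions acting locally nilpotently.

The symmetric elements of $\mathfrak d$ have the same zeros as $\mathfrak d$, so they do not all lie in that ideal. We can therefore choose a symmetric $h\in\mathfrak d$ acting injectively on $S_0$, or on any finite number of such modules. A tilde will denote localization at $h$.

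By (3.1), $\tilde S_0$ is a simple $B^{\otimes k}[h^{-1}]$-module. Ideals of a Noetherian ring extend to ideals of an Ore localization. So an ideal of $B^{\otimes k}$ either kills $\tilde S_0$ or kills no nonzero vector. It follows that:

- the annihilator $\mathfrak p_i$ of $\tilde S_0$ in the $i$-th copy of $B$ is prime;
- $\omega_1\otimes\dots\otimes\omega_k$ acts nontrivially whenever each $\omega_i\notin\mathfrak p_i$.

A simple $k$-point module $S$ with $\mathfrak dS\ne0$ is, over $C$, a finite direct sum of conjugates $\sigma S_0$ of such a module. After localization, the space in the definition of admissibility spans the same $A_k[h^{-1}]$-module as the first copy of $K_1$. Hence $S$ is admissible exactly when no $\mathfrak p_i$ contains $K_1$.

**Lemma 12.** If $b\in B^{\otimes k}$ and $\pi bS=0$, then $b\tilde S=0$.

*Proof.* View $\operatorname{Hom}_\Bbbk(S,\tilde S)$ as an $A_k\otimes A_k$-module. Since $b$ acts as a differential operator, $\sigma b$ is supported on the graph of $\sigma$. So $b=-\sum_{\sigma\ne1}\sigma b$ is supported where the graph of the identity meets another graph. It is therefore killed by a power of $h\otimes1$, and $bS=0$.

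For each $j$ and large $m$ we have $h^mb\in A_kbA_kh^j$. Hence $bh^{-j}S=0$. ∎

### 7.2. The module $M(S)$

Let $S$ be admissible, and let $\tau_i$ be the type of $\mathfrak p_i$. Choose $G_i\in\mathcal G_{\tau_i}$ with $\mu(G_i)\notin\mathfrak p_i$. Put $G=\bigotimes G_i$ and $\omega=\mu^{\otimes k}(G)\in B^{\otimes k}$. By Lemma 12, $\pi S\ne0$ and $\pi\omega S\ne0$.

For $a\in A_k$, the element $\mu^{\otimes k}(aG)$ acts on $\tilde S$ as $\omega a$. Indeed, the type vector of each summand is a permutation of $(\tau_i)$. If it equals $(\tau_i)$, use Lemma 11(a). Otherwise one of its entries is smaller than the corresponding $\tau_i$, and both operators vanish by Lemma 11(b).

So for large $L$ and $a\in\mathfrak d^L$, the element $u_a$ of Lemma 5 acts on $S^{\mathfrak S_k}$ as $\pi\omega a$. Since $\mathfrak d^LC=\mathfrak d^L\cdot U$, we obtain:

**(∗)** For each $y\in\mathfrak d^LC$, some element of $U$ acts on $S^{\mathfrak S_k}$ as $\pi\omega y$. The same element works for every admissible $C\rtimes\mathfrak S_k$-module with the same multiset of types.

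If $0\ne v\in S^{\mathfrak S_k}$, then $Cv=S$, so $\mathfrak d^LCv=S$. By (∗), $Uv\supset\pi\omega S$. Hence
$$M(S)=U\pi\omega S$$
is the smallest nonzero submodule of $S^{\mathfrak S_k}$. It has finite GK dimension, because $S$ does.

### 7.3. Uniqueness

Let $S'$ be an admissible $k'$-point module such that $M(S')$ and $M(S)$ have the same annihilator. Take a common $N$.

Some $u_a$ is nonzero on $M(S)$, and hence on $M(S')$. By Lemma 5, $k'\ge k$, and by symmetry $k'=k$. By Lemma 11(b), some permutation of the type vector of $S'$ dominates $(\tau_i)$ entrywise. By symmetry the two multisets of types agree. So (∗) holds on $S\oplus S'$.

Now suppose $M(S)\cong M(S')$ but $S\not\cong S'$. A nonzero vector $(v,v')$ in the graph of the isomorphism generates $S\oplus S'$ over $C$. By (∗), the graph contains $\pi\omega S\oplus0$, which is absurd.

### 7.4. Existence and growth

Let $M$ be a nontrivial simple module that has finite GK dimension or nonzero annihilator. By Proposition 8 or 7, some $J_{k+1,N}$ kills $M$. Take $k$ minimal. Then $J_{k,L}M=M$ for all $L$.

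By Proposition 10, the cyclic $C$-module $\check M$ has a simple quotient $S_0$, and $M$ embeds in it. By Lemma 4(b), $\mathfrak dS_0\ne0$.

Suppose $\mathfrak p_i\supset K_1$. Then $\tilde S_0$ is a $\mathcal D$-module in the variable $x_i$. Form the $C$-module $S_1=\Omega^1\otimes_AS_0$ using the $i$-th copy of $A$. Let $\mathrm d_i:\tilde S_0\to\tilde S_1$ be the de Rham map in $x_i$. It commutes with $\mathcal V$. We check three facts.

*The module $S_1$ is simple.* The $i$-th copy of $K_1$ acts on $\tilde S_1$ as $\operatorname{End}_A\Omega^1$. So the image of $C$ contains $\mathfrak d^L\operatorname{End}_A\Omega^1$ for large $L$. Contracting a nonzero submodule $Y\subset S_1$ with all vector fields gives a nonzero submodule of $S_0$, hence all of $S_0$. Thus $Y\supset\Omega^1\otimes\mathfrak d^LS_0=S_1$.

*We have $\mathrm d_iM\subset S_1$.* For $m\in M$, (3.1) gives $j$ with $\mathfrak d^j\mathrm d_im\subset S_1$. Since $m\in J_{k,L}^jm$, Lemma 4(b) gives $\mathrm d_im\in C\mathfrak d^j\mathrm d_im\subset S_1$.

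*We have $\mathrm d_iM\ne0$.* Otherwise the $i$-th copy of $\mathcal V$ kills $M$. For large $L$, the proof of Lemma 5 shows that $\mu(\mathfrak d^LT_k)$ acts by sums of products with one vector field from each copy. Then $J_{k,L}M=0$, a contradiction.

So we may replace $S_0$ by $S_1$. This gives $\mathfrak p_i$ the type $\Omega^1$ and leaves the other primes unchanged. After at most $k$ steps, no $\mathfrak p_i$ contains $K_1$.

The induced $k$-point module $\bigoplus_\sigma\sigma S_0$ is semisimple by Maschke's theorem, and its invariants are isomorphic to $S_0$. Hence $M$ embeds in $S^{\mathfrak S_k}$ for an admissible summand $S$. Thus $M\cong M(S)$.

For $0\ne w\in M(S)$ we have $Cw=S$ and $w\in J_{k,L}w$. Lemma 9 gives
$$kn\le\operatorname{GKdim}S\le\operatorname{GKdim}M(S)\le\operatorname{GKdim}S.$$
This number is an integer by §3. Theorem A is proved. ∎

### 7.5. Primitive ideals

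By Theorem A, the nonzero primitive ideals are the ideals $\operatorname{Ann}_UM(S)$. We claim that this ideal and the pair $(k,\operatorname{Ann}_CS)$ determine each other.

The ideal $\operatorname{Ann}_CS$ determines $\operatorname{Ann}\tilde S$, whose minimal primes are the conjugates of $\operatorname{Ann}\tilde S_0$. So it determines the $\mathfrak p_i$ up to order, and the possible choices of $\omega$. By Lemma 12, an element $u$ kills $U\pi\omega S$ exactly when $uU\omega$ kills $\tilde S$. This proves one direction.

Conversely, suppose $M(S)$ and $M(S')$ have the same annihilator. By §7.3, $k=k'$ and (∗) holds on both modules. Let $\mathfrak i=\operatorname{Ann}_CS'$ and $0\ne v\in M(S)$. If $\mathfrak iS\ne0$, then $\mathfrak d^L\mathfrak iv=S$. So $\pi\omega yv\ne0$ for some $y\in\mathfrak d^L\mathfrak i$. The corresponding element of $U$ kills $M(S')$ but not $M(S)$, a contradiction. The claim follows by symmetry.

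It remains to list the ideals $\operatorname{Ann}_CS$. Any finite subset of $X$ lies in a principal open set $X_f$ with étale coordinates. So we may assume that $f^{\otimes k}$ divides $h$ for such an $f$. On $X_f$ one has $B[f^{-1}]\cong\mathcal D(X_f)\otimes U(\mathfrak g_N)$, and $K_1$ generates the augmentation ideal of the second factor [BI]. Hence
$$\tilde C\cong\mathcal D(X^k_h)\otimes U(\mathfrak g_N)^{\otimes k}.$$
The first factor is central simple, so $\operatorname{Ann}\tilde S_0=\mathcal D(X_h^k)\otimes\mathfrak q$. Let $\mathfrak q_i$ be the contraction of $\mathfrak q$ to the $i$-th copy of $U(\mathfrak g_N)$. It is prime.

The centre of $\operatorname{Frac}(U(\mathfrak g_N)/\mathfrak q_i)$ acts on the simple module $\tilde S_0$ by endomorphisms, so it equals $\Bbbk$ by Quillen's lemma. For enveloping algebras of finite-dimensional Lie algebras, this condition characterizes the primitive ideals among the primes [IrS]. Thus $\mathfrak q_i$ is primitive.

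The tensor product of these $k$ central simple fraction rings is simple. So a nonzero ideal of $\bigotimes_i U(\mathfrak g_N)/\mathfrak q_i$ contains a nonzero pure tensor. Such a tensor acts nontrivially on $\tilde S_0$, as in §7.1. Therefore $\mathfrak q$ is generated by the $\mathfrak q_i$.

Changes of coordinates act through a connected group with Lie algebra $\mathfrak g_N$, so they fix each $\mathfrak q_i$. Thus $\operatorname{Ann}_CS$ and the multiset $\{\mathfrak q_i\}$ determine each other. Admissibility says that each $\mathfrak q_i$ lies in $\mathcal P$.

Every multiset occurs. Take simple $\mathfrak g_N$-modules $W_i$ with annihilators $\mathfrak q_i$, and the $\mathcal D$-module $\delta_x$ at a point $x\in X_h^k$. Then $S_0=\delta_x\otimes W_1\otimes\dots\otimes W_k$ is simple over $\tilde C$. It is simple over $C$ because $h$ acts locally finitely. Take a simple summand of its induced $k$-point module. Theorem C is proved. ∎

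## 8. Proof of Corollary B

(1) Suppose $\mathcal Vv\ne0$. Since $\mathcal V$ is finitely generated, $U\mathcal Vv$ has a simple quotient. Since $\mathcal V$ is perfect, this quotient is nontrivial. Apply Theorem A.

(2) Theorem A gives a unique admissible $S$, with $k=1$. Differentiability is automatic by part (3). By §7.2, $M(S)\supset\mu(\mathcal G_\tau)S$, where $\tau$ is the type of $S$. If $\tau=[r]$, the right side is a nonzero $A\mathcal V$-submodule, hence all of $S$. If $\tau=\Omega^p$, then $S=\Omega^p\otimes P$, and the right side is the nonzero $\mathcal V$-submodule $\mathrm d(\Omega^{p-1}\otimes P)$.

(3) We first show that every nonzero $A\mathcal V$-module of GK dimension less than $2n$ has a nonzero vector killed by some $K_N$.

By Proposition 10, a vector killed by any $J_{k,N}$ is killed by some $J_{2,L}$. By Proposition 8, there is such a vector $v\ne0$. We may take $L\ge2$, so that $J_{2,L}$ also kills $A$. The Leibniz rule shows that $J_{3,L}$ kills $t_av$, since in each term two of the three vector fields act on the same factor. Enlarging $L$, we may therefore assume that $J_{2,L}$ kills $v$ and every $t_av$.

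Define $\lambda_a:T_2\to A\otimes\mathcal V$ by $\xi\otimes\eta\mapsto\xi(t_a)\otimes\eta$. For symmetric $G\in I^LT_2$,
$$0=\mu(G)t_av=2\lambda_a(G)v.$$
The set of $G$ with $\lambda_a(G)v=0$ is a module over $A\otimes1$. With $\sigma$ the flip, we have
$$(f\otimes1)(1+\sigma)G-(1+\sigma)\big((1\otimes f)G\big)=(f\otimes1-1\otimes f)G.$$
So this set contains $I^{L+1}T_2$. The maps $\lambda_a$ are $A_2$-linear and jointly onto. Hence $K_{L+1}v=0$.

Next, $K_N$ is a Lie algebra over $A$. It is spanned over $A$ by the $s^\alpha\xi$ with $s_a=t_a(z)-t_a(x)$, $|\alpha|\ge N$ and $\xi\in\Xi$. Apply (2.2) with $x$ as a parameter. It writes $s^{\alpha+\beta}\xi$ as an $A$-combination of brackets $[s^{\alpha'}\xi',s^{\beta'}\xi'']$ with $|\alpha|\le|\alpha'|\le|\alpha|+c$ and $|\beta|\le|\beta'|\le|\beta|+c$. Hence $K_{2N}\subset[K_N,K_N]$, and $K_N$ is a finitely generated Lie algebra over $A$.

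Now let $M$ be as in (3). Let $M'$ be the submodule of vectors killed by some $K_N$. If $M'\ne M$, the first step gives $v\notin M'$ with $K_Nv\subset M'$. By finite generation of $K_N$, we have $K_LK_Nv=0$ for some $L\ge N$. Then $K_{2L}v=0$, a contradiction. So $M'=M$. Since $M$ is finitely generated, a single $K_N$ kills it. ∎

## 9. Proof of Theorem D

Put $\mathcal R=(\operatorname{Sym}\mathcal V)\#U$. Poisson ideals are the $\mathcal R$-submodules of $\operatorname{Sym}\mathcal V$. A bar marks commutative analogues: $\bar{\mathcal V}\subset\operatorname{Sym}\mathcal V$, $\bar\mu$, $\bar K_{k,N}$ and $\bar J_{k,N}$. Let
$$R_k=R_{k,N}=(A_k\otimes\operatorname{Sym}\mathcal V)/(\bar K_{k,N})=\operatorname{Sym}_{A_k}\mathcal A_{k,N}.$$
This is a finitely generated commutative algebra. An $R_k$-module is *equivariant* if it has a compatible action of $\mathcal V$. It is then an $\mathcal R$-module.

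### 9.1. Natural modules

Let $\mathbf G=\operatorname{Aut}\Bbbk[[s_1,\dots,s_n]]$. It is an extension of $GL_n$ by a pro-unipotent group. For a rational $\mathbf G^k$-module $W$, let $F(W)$ be the module of sections of the bundle on $X^k$ associated with the torsor of formal coordinates.

The functor $F$ is exact and respects tensor products, and $F(W)$ carries $k$ commuting actions of $\mathcal V$ by Lie derivatives. Examples are modules of tensor fields and their jets.

Call an $A_k\#U$-module *natural* if it is a directed union of subquotients of modules $F(W)$ with $\dim W<\infty$, taken with the diagonal action. This class is closed under subquotients and direct sums.

**Lemma 13.** (a) Let $0\ne h\in\mathfrak d_k$. Every $A_k[h^{-1}]\#U$-submodule of $F(W)[h^{-1}]$ comes from a subrepresentation of $W$. The functor $W\mapsto F(W)[h^{-1}]$ is fully faithful, and its image contains $Y[h^{-1}]$ for every natural $Y$.

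(b) Suppose a natural $A_{k+m}$-module is supported where each of the last $m$ points equals one of the first $k$. Then it is natural over $A_k$.

*Proof.* (a) For the first claim we may assume $\dim W<\infty$. By (3.1), a submodule is stable under all $k$ actions. Pull it back to a frame bundle of sufficiently high finite order over $X_h^k$. This variety is connected, and the lifted vector fields span its tangent spaces. We obtain a subconnection of the trivial connection $\mathcal O\otimes W$. It has the form $\mathcal O\otimes W'$, and $W'$ is $\mathbf G^k$-stable. The other claims follow by taking graphs, quotients and unions.

(b) Let $Y_1/Y_2$ be a subquotient of $F(W)$ with the given support, where $\dim W<\infty$. Let $I_\phi$ be the ideals of the loci $\{z_j=x_{\phi(j)}\text{ for all }j\}\cong X^k$. Repeated use of the Artin–Rees lemma gives
$$Y_1\cap\bigcap_\phi I_\phi^LF(W)\subset Y_2$$
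for large $L$. So $Y_1/Y_2$ is a subquotient of $\bigoplus_\phi F(W)/I_\phi^LF(W)$. Each summand is a jet bundle on $X^k$, hence of the form $F(W')$. ∎

Call an equivariant $R_{k,N}$-module *good* if it is finitely generated and natural.

**Theorem 14.** Every good module is Noetherian over $\mathcal R$.

In particular, tensor products of modules of tensor fields are Noetherian over $\mathcal V$. This is the Noetherianity assertion of [FKK, Conjecture F] for the full Lie algebra $\mathcal V$.

*Deduction of Theorem D.* The proof of Proposition 7 uses only the adjoint action. It therefore shows that a nonzero Poisson ideal contains some $\bar J_{k,N}$. So it suffices to show that each $\bar J_{j,N}/\bar J_{j+1,N}$ is Noetherian over $\mathcal R$.

This module is a quotient of $\mathfrak d_j^NT_j\otimes_{A_j}R_{j,N}$, by the map $H\otimes(a\otimes s)\mapsto\bar\mu(aH)s$. The part of degree $m$ in that tensor product is a quotient of
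$$\mathfrak d_j^NT_{j+m}\Big/\mathfrak d_j^N\sum_{i\le m}\mathfrak a(z_i)^NT_{j+m}.$$
This is natural over $A_j$ by Lemma 13(b), so Theorem 14 applies. For ideals of $U$, pass to associated graded ideals. ∎

### 9.2. Proof of Theorem 14

We use induction on the dimension $e$ of the support of $Y$ in $\operatorname{Spec}R_{k,N}$, for all $k$ and $N$ at once. Call a good module *small* if its support has dimension less than $e$. Small modules are Noetherian by induction.

**Step 1: reduction to a critical module.** In characteristic zero, the minimal primes over the $\mathcal V$-stable ideal $\operatorname{Ann}Y$ are $\mathcal V$-stable. Filtering $Y$, we may assume that it is killed by a stable prime $\mathfrak p$ with $\dim R_k/\mathfrak p=e$. Its torsion submodule is equivariant and small.

By induction on rank, we may assume that $Y$ is *critical*. This means that it is torsion-free over $R_k/\mathfrak p$, and that every nonzero equivariant submodule has full rank.

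If $\mathfrak p\supset\mathfrak d_k$, then some $I(x_i,x_j)$ kills $Y$. By Lemma 13(b), $Y$ is then a good $R_{k-1,2N}$-module. Repeating this and using Lemma 1, we may assume $\mathfrak p\cap A_k=0$. If $k=0$, then $Y$ is finite-dimensional, so assume $k\ge1$.

Fix a nonzero symmetric $h\in\mathfrak d_k$. We may replace $Y$ by any nonzero good submodule $Y_1\subset Y[h^{-1}]$, since $Y/(Y\cap Y_1)$ is small.

**Step 2: splitting off tensor fields.** As in (3.1), $R_k[h^{-1}]=R_1^{\otimes k}[h^{-1}]$. Also $R_1=F(R^0)$, where $R^0$ is the symmetric algebra on formal vector fields modulo those vanishing to order $N$. By Lemma 13(a), $Y[h^{-1}]=F(W)[h^{-1}]$ for a $\mathbf G^k$-equivariant $(R^0)^{\otimes k}$-module $W$.

Call the index $i$ *active* if the $i$-th copy of $\bar{\mathcal V}$ acts nontrivially. Renumber so that the active indices are $1,\dots,l$. Choose an irreducible subrepresentation $V_1\otimes\dots\otimes V_k\subset W$. The submodule it generates has the form $W'\otimes V_{l+1}\otimes\dots\otimes V_k$.

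Replace $Y$ by the $R_k$-submodule generated by $F(V_1\otimes\dots\otimes V_k)$. Then
$$Y=Y'\otimes F_{l+1}\otimes\dots\otimes F_k .$$
Here $Y'\subset F(W')$ is a good $R_l$-module, the $F_i=F(V_i)$ are simple $A\mathcal V$-modules of tensor fields, and $\operatorname{Sym}\mathcal V$ acts through $Y'$ alone.

By Lemma 13(a), the equivariant submodules of $Y[h^{-1}]$ correspond to those of $W'$. So $Y$ remains critical if the $V_i$ with $i>l$ are replaced by other irreducible representations.

**Step 3: differential forms.** Consider the indices $i>l$ with $F_i=\Omega^{p_i}$. We use descending induction on $\sum p_i$.

Replacing one factor $\Omega^p$ by $\Omega^p/\mathrm d\Omega^{p-1}$ gives a Noetherian module. To see this, use the exact sequence
$$0\to H^p_{\rm dR}(X)\to\Omega^p/\mathrm d\Omega^{p-1}\to\Omega^{p+1}.$$
The left term is a finite-dimensional trivial module, so it contributes finitely many small modules. The right term is covered by the descending induction.

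Let $Y^-$ be obtained by replacing each $\Omega^{p_i}$ by $\Omega^{p_i-1}$. Let $\mathbf d:Y^-\to Y$ be the tensor product of the de Rham maps. It is $\mathcal R$-linear. If there are no such indices, then $Y^-=Y$ and $\mathbf d=1$.

The module $Y/\mathbf dY^-$ embeds in the direct sum of the modules just considered, so it is Noetherian. If some $p_i=0$, then $Y^-=0$ and we are done. So assume that each $F_i$ has type $[1]$ or $\Omega^{p_i}$ with $p_i\ge1$.

**Step 4: symmetrization.** Put $Z=\bigoplus_\sigma\sigma Y$, so that $Y\cong Z^{\mathfrak S_k}$. Let $\mathbb K$ be the total ring of fractions of $R_k/\bigcap_\sigma\sigma\mathfrak p$. Since $Y$ is critical, $\mathbb K\otimes Z$ is semisimple of finite length over $\mathbb K\#U$. By Maschke's theorem, the same holds over $(\mathbb K\#U)\rtimes\mathfrak S_k$.

Let $S$ be the projection of $Z$ to a simple summand. Then $Y$ embeds in the finite direct sum of the modules $S^{\mathfrak S_k}$. It suffices to show that $S^{\mathfrak S_k}/M$ is Noetherian for every nonzero $\mathcal R$-submodule $M$.

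Let $\psi:Y\to S^{\mathfrak S_k}$ be the surjection induced by $\pi$. For each $L$, the space $\mathfrak d_k^LM$ is nonzero and is stable under $R_k$, $\mathcal V$ and $\mathfrak S_k$. It therefore spans the simple summand over $\mathbb K$. So
$$gS\subset\mathfrak d_k^LM\quad\text{for some }g\in R_k\setminus\mathfrak p.\tag{9.1}$$

**Step 5: separation.** The module $Z[h^{-1}]$ carries $k$ commuting actions of $\mathcal V\ltimes\bar{\mathcal V}$. They have finite order, because $\mathbf G^l$ acts on $W'$ through an algebraic quotient. By (3.1) and its commutative analogue, they descend to $S[h^{-1}]$.

The first assertion of Lemma 4, and Lemma 5, hold for these actions with $\mathcal R$ in place of $U$. The proofs are unchanged, with $\bar{\mathcal V}$ acting trivially on functions.

For an active index $i$, let $r_i\ge0$ be maximal such that the $i$-th copy of $\bar K_{r_i}$ is nonzero in the domain $(R_k/\mathfrak p)[h^{-1}]$. Regard these numbers as new types, ordered by size and placed above all the types of §6.

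The commutative versions of (3.2) and (3.3) hold for all $r\ge0$, without the term $\delta_{r1}\xi(f)$. They show that the space $I^{2r}(\bar{\mathcal V}\otimes\bar{\mathcal V})$ has properties (a) and (b) of Lemma 11 for the new type $r$. Nonvanishing holds because the ring is a domain.

Fix $G_i$ with nonzero action for $i\le l$. For $i>l$, let $G_i$ vary in the space attached to the type of $F_i$. Put $\omega=\mu^{\otimes k}(\bigotimes G_i)$. As in §7.2, for large $L$ and $a\in\mathfrak d_k^L$, some element of $\mathcal R$ acts on $S^{\mathfrak S_k}$ as $\pi\omega a$. Hence
$$M\supset\pi\omega\,\mathfrak d_k^LM.\tag{9.2}$$

On $Y[h^{-1}]$ we have $\omega=\mathbf d\circ b\,\theta$. Here $b\in(R_k/\mathfrak p)[h^{-1}]$ is the fixed nonzero product of the active factors. The map $\theta:Y\to Y^-$ is $R_k$-linear. It is a tensor product of contractions $\iota_\xi$ and of endomorphisms from $\mu(I^2T_2)$.

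Contractions span $\Omega^{p-1}$, and $\mu(I^2T_2)F_i=F_i$ for type $[1]$ by simplicity. So finitely many choices of the $G_i$ give $\sum\theta(Y)=Y^-$. Take one $L$ for all these choices. Multiply $g$ in (9.1) by a power of $h$ so that $bg\in R_k/\mathfrak p$. Then (9.1) and (9.2) give
$$M\supset\psi\,\mathbf d(bgY^-).$$

Put $Y''=\{y\in Y^-:\psi\,\mathbf d(R_ky)\subset M\}$. This is an equivariant submodule containing $bgY^-$, so $Y^-/Y''$ is small. Together with Step 3, this shows that $Y/\mathbf dY''$ is Noetherian. Its quotient $S^{\mathfrak S_k}/M$ is therefore Noetherian. ∎
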